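\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Isospectral compactness in dimension four]{On isospectral compactness in an arbitrary conformal class in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g_0)$ be any closed 4-manifold. We prove that the metrics in the conformal class $[g_0]$ with a given Laplace spectrum form a compact set in the $C^\infty$ topology, modulo M\"obius transformations in the case of the round sphere. No condition is imposed on the Yamabe invariant, the Weyl tensor or the scalar curvature.
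\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold, and let $\Delta_g\ge0$ be its Laplacian on functions, with eigenvalues
\[
0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\cdots.
\]
Metrics that share this sequence are called isospectral. They need not be isometric \cite{Mil}, and nontrivial isospectral deformations exist even within one conformal class \cite{BrG}. The isospectral compactness problem asks whether the metrics with a given spectrum at least form a compact set in the $C^\infty$ topology, up to isometry.

For surfaces this is a theorem of Osgood, Phillips and Sarnak \cite{OPS}. In dimension three, compactness within a conformal class was proved by Brooks, Perry and Yang \cite{BPY} for negative classes and by Chang and Yang \cite{CY} for all classes. Recently Li, Wu and Zhou \cite{LWZ}, building on Anderson \cite{And}, removed the conformal restriction in that dimension.

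In dimension four the spectrum bounds the $L^2$ norm of the curvature. This norm is scale invariant, so the bound does not prevent concentration, and the known compactness theorems in a conformal class need further hypotheses. Gursky's theorem \cite{Gur} requires an $L^p$ curvature bound with $p>2$. X.~Xu \cite{Xu1,Xu2} and Chen and Xu \cite{ChX} impose conditions on the curvature. Liu and Wang \cite{LW} prove compactness of the metrics in $[g_0]$ isospectral to $g_1\in[g_0]$ when the Yamabe invariant is positive and
\[
\int_M|W|^2dv_{g_0}\le\frac1{625C_0^2},\qquad
\int_MS_{g_1}^2dv_{g_1}-\frac{(\int_MS_{g_1}dv_{g_1})^2}{\mathrm{Vol}(M,g_1)}\le\frac1{64C_0^2}.
\]
Here $W$ is the Weyl tensor, $S$ is the scalar curvature, and $C_0$ is a Sobolev constant of the class. K.~Xu \cite{KXu} obtains weak convergence of the conformal factors off a finite set, and Gromov--Hausdorff convergence when the normalized total scalar curvature is below that of the round sphere.

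Our main theorem removes all of these hypotheses.

\begin{theorem}\label{main}
Let $(M,g_0)$ be a closed connected Riemannian 4-manifold and let $g_1$ be any metric on $M$. Then the set of metrics in $[g_0]$ that are isospectral to $g_1$ is compact in the $C^\infty$ topology.
\end{theorem}

\begin{remark}
If $(M,g_0)$ is conformal to the round $S^4$, compactness is meant modulo the M\"obius group, as it must be. In all other cases the set of conformal factors is itself compact.
\end{remark}

We deduce Theorem \ref{main} from a stronger statement, in which the conformal class may vary and finitely many eigenvalues are left free.

\begin{theorem}\label{main2}
Let $M$ be a closed connected 4-manifold, let $h_j\to h$ be a $C^\infty$-convergent sequence of metrics on $M$, and let $g_j=u_j^2h_j$ with $u_j>0$ smooth. Suppose there are a metric $g_*$ on $M$ and an integer $K$ such that $\lambda_k(g_j)=\lambda_k(g_*)$ for all $j$ and all $k\ge K$. Then along a subsequence one of the following holds.
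\begin{enumerate}
\item The $u_j$ converge in $C^\infty(M)$ to a positive function.
\item $(M,h)$ is conformal to the round $S^4$, and the measures $dv_{g_j}$ converge weakly to a point mass.
\end{enumerate}
\end{theorem}

In particular, on a 4-manifold not diffeomorphic to $S^4$, a family of isospectral metrics is precompact modulo diffeomorphisms if and only if its family of conformal classes is.

Here is the idea of the proof. We choose a function $\Phi$ for which $\Tr\Phi(t\sqrt\Delta)$ tends, as $t\to0$, to a positive definite quadratic curvature integral $E$. If compactness fails, we rescale $g_j$ at its \emph{smallest} length scale. By isospectrality, the trace for the rescaled metrics tends to $E$ for every fixed $t$, however large. On the other hand, we show that for large $t$ this trace sees only the curvature that varies slowly at the chosen scale. Hence all the curvature varies slowly, and every blow-up limit is flat. The choice of the smallest scale matters because it makes all the limits noncompact. A closed limit would have a zero eigenvalue, which contributes to the trace for all $t$.

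Several ingredients are borrowed. The bounds for derivatives of curvature follow \cite{Gi,BPP}, and heat invariants are combined with normalization of the maximal curvature in \cite{LWZ}. Our treatment of the conformal factor follows \cite{CY,LZ,KXu}. Proposition \ref{ends} is a theorem of Huber type, close to those of \cite{CH,ChL}. Playing the second heat invariant against the large time behavior of a trace is an idea from the theory of resonances \cite{SZ,Tang}.

We do not settle the conformal problem in dimensions $n\ge5$, where the $L^2$ curvature bound is lost under blow-up. Nor do we settle the unrestricted problem in dimension four, where our proof gives no control of the ends of the limits.

Sections 2 and 3 introduce and estimate a density for the trace. Section 4 describes the blow-up limits, Section 5 evaluates the trace on them, and Section 6 proves the theorems. One perturbation lemma is proved in the appendix.

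\section{Preliminaries}

All manifolds are four-dimensional. We write $\delta$ for the Euclidean metric, $B_r$ for the Euclidean ball about $0$, $\partial$ for coordinate derivatives, and $H^s=W^{s,2}$.

\subsection{Heat invariants}
On a closed manifold, $\Tr e^{-t\Delta}\sim(4\pi t)^{-2}\sum_m a_mt^m$, where $a_0$ is the volume and
\begin{equation}\label{a2}
\frac{a_2}{16\pi^2}=\int q(\Rm)\,dv,\qquad q(\Rm)=\frac{|W|^2+|\Ric^\circ|^2+\frac{29}{12}S^2}{2880\pi^2}.
\end{equation}
Here $\Ric^\circ$ is the traceless Ricci tensor. Thus $q$ is a positive definite invariant quadratic form on algebraic curvature tensors. For $m\ge3$ there is $c_m>0$ such that
\begin{equation}\label{am}
(-1)^ma_m=c_m\int\big((m^2-m-1)|\nabla^{m-2}S|^2+2|\nabla^{m-2}\Ric|^2\big)dv+\int P_m\,dv,
\end{equation}
where $P_m$ is a universal combination of contractions of $\nabla^{i_1}\Rm\otimes\dots\otimes\nabla^{i_l}\Rm$ with $l\ge3$ and $i_1+\dots+i_l=2(m-l)$; see \cite{Gi,BGO}.

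We also use the standard form of the local expansion for an even Schwartz function $f$. As $t\to0$, in the $C^\infty$ topology,
\begin{equation}\label{exp}
\begin{split}
f(t\sqrt\Delta)(x,x)={}&\frac1{8\pi^2t^4}\int_0^\infty\! f(s)s^3ds+\frac{S}{48\pi^2t^2}\int_0^\infty\! f(s)s\,ds\\
&+f(0)\big(q(\Rm)+c\,\Delta S\big)+O(t^2),
\end{split}
\end{equation}
with a universal constant $c$.

\subsection{Conformal change of metric}
Let $g=u^2h$, and put $w=\log u$ and $v=1/u$. The Schouten tensors $P=\frac12(\Ric-\frac S6g)$ satisfy
\begin{equation}\label{schouten}
P_g-P_h=-\nabla^2w+dw\otimes dw-\tfrac12|dw|^2h=\frac{\nabla^2v}{v}-\frac{|dv|^2}{2v^2}h,
\end{equation}
with derivatives and norms taken in $h$. Also $\Delta_hu=Vu$, where $V=\frac16(S_gu^2-S_h)$. The $L^2$ norm of a covariant 2-tensor is conformally invariant. So on any open set, the $L^2(h)$ norms of $P_g$, $P_h$ and $V$ are at most $C(\|\Rm_g\|_{L^2(g)}+\|\Rm_h\|_{L^2(h)})$.

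\begin{lemma}\label{reg}
Let $h_j\to h$ smoothly on compact subsets of a connected manifold $U$. Let $u_j=e^{w_j}$ be smooth solutions of $\Delta_{h_j}u_j=V_ju_j$ with $\|V_j\|_{L^2}\le\Lambda$, and suppose that the means of $w_j$ over some fixed ball are bounded. Then a subsequence of $u_j$ is bounded in $H^1_{\rm loc}$ off a finite set. If $V_j\to0$ in $L^2_{\rm loc}$, a subsequence of $w_j$ converges strongly in $H^1_{\rm loc}(U)$ to the logarithm of a positive harmonic function.
\end{lemma}

\begin{proof}
Testing $|dw_j|^2=\Delta w_j-V_j$ with the square of a cutoff gives $\int_{B(x,\rho)}|dw_j|^2\le C(\Lambda)\rho^2$ on small balls. So $w_j$ is bounded in $H^1_{\rm loc}$. By the Poincar\'e and John--Nirenberg inequalities, $u_j^{p_0}$ is bounded in $L^1_{\rm loc}$ for some $p_0=p_0(\Lambda)>0$, which we take irrational. For $p\ne1$ and a cutoff $\chi$, testing the equation with $\chi^2u_j^{p-1}$ gives
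\[
\|\chi u_j^{p/2}\|_{H^1}^2\le C_p\int(\chi^2+|d\chi|^2)u_j^p+C_p\|V_j\|_{L^2(\operatorname{supp}\chi)}\|\chi u_j^{p/2}\|_{L^4}^2 .
\]
Where $V_j$ is small in $L^2$, the embedding $H^1\subset L^4$ absorbs the last term. Taking $p=p_0,2p_0,4p_0,\dots$ finitely many times, and then $p=2$, bounds $u_j$ in $H^1$. Along a subsequence this applies near every point except the finitely many large atoms of the weak limit of $V_j^2dv$.

If $V_j\to0$, there are no exceptional points. The weak limit $w$ of $w_j$ then has $e^w$ harmonic. Finally
\[
\int\chi|dw_j|^2=\int\langle d\chi,dw_j\rangle-\int\chi V_j\to\int\langle d\chi,dw\rangle=\int\chi|dw|^2,
\]
so the convergence is strong.
\end{proof}

\subsection{A density for the trace}
Say that a function is of \emph{type $a$} if it is real, even and Schwartz, with Fourier transform supported in $[-a,a]$. Fix $\Theta$ of type $1$ with $\Theta(0)=1$. A suitable linear combination $\Phi$ of $\Theta(s),\Theta(s/2),\Theta(s/3)$ is of type $1$ and satisfies
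\begin{equation}\label{Phi}
\Phi(0)=1,\qquad\int_0^\infty\Phi(s)s\,ds=\int_0^\infty\Phi(s)s^3ds=0.
\end{equation}
On a complete manifold put
\[
k_g(x)=\Phi(\sqrt{\Delta_g})(x,x),\qquad
\kappa_g=\Theta(\sqrt{\Delta_g})k_g-\Psi(\sqrt{\Delta_g})S_g,
\]
where $\Psi$ is the function of type 2 given by Lemma \ref{torus} below. Its role is to remove the part of $k_g$ that is linear in the curvature.

By finite propagation speed \cite{CGT}, $\kappa_g(x)$ depends only on the metric in $B(x,3)$, and it does so continuously for the $C^\infty$ topology. By \eqref{Phi}, $k_g$ and $\kappa_g$ vanish where this ball is Euclidean. The density at scale $t$ is $\kappa_{g,t}=t^{-4}\kappa_{t^{-2}g}$. We will have $\Psi(0)=0$, so on a closed manifold
\begin{equation}\label{trace}
\int\kappa_{g,t}\,dv_g=\Tr\Phi(t\sqrt{\Delta_g}).
\end{equation}

Let $\T=\R^4/(100\mathbb Z)^4$. For a symmetric 2-tensor $\gamma$, let $\mathcal R\gamma$ be the linearization at $\delta$ of the curvature tensor in the direction $\gamma$. For a constant algebraic curvature tensor $A$, let $\gamma_A$ be the quadratic term of a metric with curvature $A$ in normal coordinates, so that $\mathcal R\gamma_A=A$.

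\begin{lemma}\label{torus}
There are a function $\Psi$ of type $2$ with $\Psi(0)=0$ and a quadratic map $Q$, from smooth symmetric 2-tensors on $\T$ to $L^2(\T)$, with the following properties. In (a) and (b), $g=e^{2w}(\delta+\gamma)$ is a smooth metric on $\T$ with $\|w\|_{H^2}+\|\gamma\|_{C^2}$ sufficiently small.
\begin{enumerate}
\item[(a)] $\int_\T|\kappa_g|\,dv_g\le C(\|w\|_{H^2}^2+\|\gamma\|_{C^2}^2)$.
\item[(b)] If $w=0$, then $\|\kappa_g-Q(\gamma)\|_{L^2}\le C\|\gamma\|_{C^2}^3$.
\item[(c)] $\|Q(\gamma)\|_{L^2}\le C\|\gamma\|_{H^2}^2$, and $Q(\gamma_n)\to Q(\gamma)$ in $L^2$ whenever $\gamma_n\rightharpoonup\gamma$ in $H^2$.
\item[(d)] $Q(\gamma+\mathcal L_Z\delta)=Q(\gamma)$ for every vector field $Z$. On $B_2$, $Q(\gamma)$ depends only on $\gamma|_{B_6}$, and it equals $q(A)$ if $\gamma=\gamma_A$ on $B_6$.
\end{enumerate}
\end{lemma}

The proof is in the appendix.

\section{Some norm estimates}

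\begin{lemma}\label{deriv}
If $|\Rm|\le1$ on a closed manifold, then $\|\nabla^p\Rm\|_{L^2}^2\le C_p\sum_{m=2}^{p+2}|a_m|$ for all $p\ge0$, with universal $C_p$.
\end{lemma}

\begin{proof}
For $p=0$ use \eqref{a2}. Let $m=p+2\ge3$. By the second Bianchi identity, $\int|\nabla^p\Rm|^2$ equals $\int(4|\nabla^p\Ric|^2-|\nabla^pS|^2)$ up to terms of the form $\int P_m$. In view of \eqref{am}, it suffices to bound such terms.

Consider one with $l\ge3$ factors, and put $s=m-l<p$. If $s=0$, it is at most $C\int|\Rm|^2$. Otherwise integrate by parts until no factor carries more than $s$ derivatives. Hamilton's inequality \cite[\S12]{Ham} gives
\[
\int|\nabla^i\Rm|^{2s/i}\le C\|\Rm\|_\infty^{2(s/i-1)}\int|\nabla^s\Rm|^2\qquad(1\le i\le s),
\]
with universal $C$. By H\"older's inequality the term is at most $C\int|\nabla^s\Rm|^2$, and the lemma follows by induction.
\end{proof}

A function that is small in $H^2$ need not be uniformly small. The next observation lets us use the locality of $\kappa$ nevertheless.

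\begin{lemma}\label{cross}
Let $g=e^{2w}(\delta+\gamma)$ on a shell $\{a\le|x|\le a+4\}$ with $1\le a\le40$. If $\|w\|_{H^2}+\|\gamma\|_{C^0}$ is small, every curve crossing the shell has $g$-length greater than $3$.
\end{lemma}

\begin{proof}
Put $m(s)=\max_{|x|=s}|w|$. Since $H^2(S^3)\subset C^0$, we have $\int_a^{a+4}m\le C\|w\|_{H^2}$. The length is at least $(1-C\|\gamma\|_{C^0})\int_a^{a+4}(1-m(s))\,ds$.
\end{proof}

\begin{lemma}\label{rough}
Let $g=e^{2w}h$ in a chart $B_{10}$ of a complete manifold. If $\|w\|_{H^2}+\|h-\delta\|_{C^2}$ is small, then, with norms taken on $B_{10}$,
\[
\int_{B_1}|\kappa_g|\,dv_g\le C\big(\|\partial^2w\|_{L^2}^2+\|\partial w\|_{L^4}^4+\|\partial^2h\|_{C^0}^2+\|\partial h\|_{C^0}^4\big).
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the affine function for which $w'=w-\ell$ and $\partial w'$ have mean zero, and put $h'=e^{2\ell}h$. Then $\|w'\|_{H^2}\le C\|\partial^2w\|_{L^2}$ and $|\partial\ell|\le C\|\partial w\|_{L^4}$. Choose a polynomial map $\psi$ of degree two, close to the identity, such that $\psi^*h'-\delta$ and its first derivatives vanish at $0$. Its second derivatives are $O(|\partial h'(0)|)$. Hence on $B_9$
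\[
\|\psi^*h'-\delta\|_{C^2}\le C(\|\partial^2h\|_{C^0}+\|\partial h\|_{C^0}^2+|\partial\ell|^2).
\]
Multiply $w'\circ\psi$ and $\psi^*h'-\delta$ by a cutoff equal to $1$ on $B_7$ and supported in $B_8$, and regard the resulting metric as a metric on $\T$. By Lemma \ref{cross}, this does not change $\kappa$ on $B_2\supset\psi^{-1}(B_1)$. Now apply Lemma \ref{torus}(a).
\end{proof}

The next estimate says that where the curvature is small, $\kappa$ sees only its slowly varying part.

\begin{lemma}\label{fine}
For every $\eta>0$ there are $\sigma,C_\eta>0$ with the following property. Let $x$ be a point of a closed manifold at which the injectivity radius exceeds $10$, and suppose that $m:=\max_{p\le2}\sup_{B(x,10)}|\nabla^p\Rm|\le\sigma$. Put $A=(1+\nabla^*\nabla)^{-1}\Rm$. Then
\[
\int_{B(x,1)}|\kappa_g-q(A)|\le\eta\int_{B(x,10)}(|\Rm|^2+|A|^2)+C_\eta\int_{B(x,10)}|\nabla A|^2+C_\eta m^3.
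\]
\end{lemma}

\begin{proof}
Norms are taken on $B_{10}$ unless indicated, and $Q(\gamma)$ is computed after cutting $\gamma$ off outside $B_7$.

\emph{Step 1.} There is a bounded linear map $\mathcal K:L^2\to H^2$, preserving smoothness, such that $\gamma-\mathcal K\mathcal R\gamma$ has the form $\mathcal L_Z\delta$ for every smooth $\gamma$. To see this, let $\mathcal P$ be the regularized Poincar\'e operator of \cite{CM}. It maps $H^s$ to $H^{s+1}$ on the ball, and $d\mathcal P+\mathcal Pd=1$ on forms of positive degree. Put
\[
e_i=\tfrac12\gamma_{ik}dx^k,\qquad\omega_{ij}=\tfrac12(\partial_j\gamma_{ik}-\partial_i\gamma_{jk})dx^k.
\]
Then $de_i=-\omega_{ij}\wedge dx^j$, and up to sign the components of $d\omega_{ij}$ are those of $\mathcal R\gamma$. With $\theta_{ij}=\mathcal P\omega_{ij}$ we get $d(e_i+\theta_{ij}dx^j)=-\mathcal Pd\omega_{ij}\wedge dx^j$. So for some functions $Z_i$,
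\[
e_i+\theta_{ij}dx^j=dZ_i-\mathcal P(\mathcal Pd\omega_{ij}\wedge dx^j).
\]
Taking the symmetric part eliminates $\theta$ and proves the claim.

\emph{Step 2.} For smooth $\gamma$ and a constant algebraic curvature tensor $\bar A$,
\begin{equation}\label{lin}
\|Q(\gamma)-q(\bar A)\|_{L^1(B_1)}\le\eta(\|\mathcal R\gamma\|_{L^2}^2+|\bar A|^2)+C_\eta\|\mathcal R\gamma-\bar A\|_{H^{-1}}^2.
\end{equation}
If not, there are $\gamma_n,\bar A_n$ that violate \eqref{lin} with $C_\eta=n$ and satisfy $\|\mathcal R\gamma_n\|_{L^2}^2+|\bar A_n|^2=1$. We may assume $\bar A_n\to\bar A$. By Step 1 and Lemma \ref{torus}(d), we may replace $\gamma_n$ by $\gamma_{\bar A_n}+\mathcal K(\mathcal R\gamma_n-\bar A_n)$. The left side is then bounded by Lemma \ref{torus}(c). So $\mathcal R\gamma_n-\bar A_n$ tends to zero in $H^{-1}$, and hence weakly in $L^2$. Thus $\gamma_n\rightharpoonup\gamma_{\bar A}$ in $H^2$. By Lemma \ref{torus}(c),(d), the left side tends to zero, which is a contradiction.

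\emph{Step 3.} In normal coordinates at $x$, we have $g=\delta+\gamma$ with $\|\gamma\|_{C^2}\le Cm$. Express tensors in the radially parallel orthonormal frame, whose connection form is $O(m)$. Then $\Rm=\mathcal R\gamma+O(m^2)$. Let $\bar A$ be the mean of $A$. The Poincar\'e inequality and the identity $\Rm-A=\nabla^*\nabla A$ give
\[
\|A-\bar A\|_{L^2}+\|\mathcal R\gamma-\bar A\|_{H^{-1}}\le C(\|\nabla A\|_{L^2}+m\|A\|_{L^2}+m^2).
\]
Also $\|q(A)-q(\bar A)\|_{L^1}\le C\|A\|_{L^2}\|A-\bar A\|_{L^2}$. Combine these bounds with Lemma \ref{torus}(b) and \eqref{lin}, the latter with a smaller $\eta$. For $\sigma$ small, the terms containing $m\|A\|_{L^2}$ are absorbed in $\eta\|A\|^2_{L^2}$, and the lemma follows.
\end{proof}

\section{Curvature concentration}

From now on $g_j=u_j^2h_j$ is as in Theorem \ref{main2}. The heat traces of $g_j$ and $g_*$ differ by the finite sum $\sum_{k<K}(e^{-t\lambda_k(g_j)}-e^{-t\lambda_k(g_*)})$, whose exponents are bounded and which vanishes at $t=0$. So $a_0,a_1,a_2$ are those of $g_*$, and each $a_m(g_j)$ is bounded.

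Define $r_j>0$ by requiring that $v_j=r_j/u_j$ and $\hat g_j=r_j^{-2}g_j=v_j^{-2}h_j$ satisfy
\begin{equation}\label{norm}
\max_M\big(v_j+|dv_j|_{h_j}+|\Rm_{\hat g_j}|_{\hat g_j}^{1/2}\big)=1.
\end{equation}
This is possible because each of the three terms is proportional to $r_j$. Since $v_j\le1$ and $\int v_j^{-4}dv_{h_j}=r_j^{-4}a_0$, the $r_j$ are bounded above. We write $\Rm_j=\Rm_{\hat g_j}$.

\begin{lemma}\label{bdd}
There are constants $c,C_p>0$, independent of $j$ and of $x\in M$, such that with respect to $\hat g_j$
\[
\|\nabla^p\Rm_j\|_{L^2}\le C_p,\qquad|\nabla^p\Rm_j|(x)\le C_p\|\Rm_j\|_{H^{p+3}(B(x,1))}.
\]
In the chart $z\mapsto\exp_x^{h_j}(v_j(x)z)$, $|z|\le c$, the function $\log(v_j/v_j(x))$ is uniformly bounded in every $C^p$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{deriv}, because $a_m(\hat g_j)=r_j^{2m-4}a_m(g_j)$. For small $c$, \eqref{norm} gives $\frac12\le v_j/v_j(x)\le\frac32$ in the chart, so $\hat g_j$ is uniformly equivalent to $\delta$ there. Kato's inequality and the scalar embeddings $W^{1,2}\subset L^4$, $W^{1,4}\subset L^8$, $W^{1,8}\subset L^\infty$ give the second bound. Finally, \eqref{schouten} expresses the Hessian of $v_j$ through the curvature and lower derivatives of $v_j$. The last assertion follows from this by induction.
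\end{proof}

Suppose $r_j$ is bounded away from zero. As $v_j$ is 1-Lipschitz and $\int v_j^{-4}dv_{h_j}$ is bounded, $v_j$ is bounded away from zero. Lemma \ref{bdd} then gives alternative (1) of Theorem \ref{main2}. So we assume from now on that
\[
r_j\to0.
\]

Given points $x_j\in M$, we pass to a subsequence and form a \emph{blow-up limit} of one of two kinds.
\begin{itemize}
\item If $v_j(x_j)\to0$, we use the charts of Lemma \ref{bdd} on larger and larger balls. Then $v_j(x_j)^{-2}h_j\to h_N:=\delta$ on $N:=\R^4$, and $v_j/v_j(x_j)\to v$ locally uniformly, with $v(0)=1$. We call this limit \emph{Euclidean}.
\item If $v_j(x_j)$ has a positive limit, we take $(N,h_N)=(M,h)$ and $v=\lim v_j$. We call this limit \emph{global}.
\end{itemize}
In both cases $v\ge0$ is 1-Lipschitz. By Lemma \ref{bdd} the convergence is smooth off $F=\{v=0\}$. Put $X=N\setminus F$, with the metric $g=v^{-2}h_N$. This metric is complete because $v$ is Lipschitz, and $\int_X|\Rm|^2dv_g<\infty$.

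\begin{proposition}\label{ends}
The set $F$ is finite, and $X$ is the pointed smooth limit of $(M,\hat g_j,x_j)$. It has infinite volume and finitely many ends. Each end has coordinates $y\in\R^4$, $|y|>R_0$, in which $g=e^{2w}\tilde h$ with
\begin{equation}\label{end}
\partial^i(\tilde h-\delta)=O(|y|^{-2-i})\quad(i\ge0),\qquad\int\big(|\partial^2w|^2+|\partial w|^4\big)dy<\infty.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{reg} and Fatou's lemma, $v^{-4}$ is locally integrable off a finite set. It is not integrable near any $p\in F$, since $v\le\mathrm{dist}(\cdot,p)$. So $F$ is finite and $X$ is connected, and completeness gives the pointed convergence. For a global limit $F\ne\emptyset$, because $\mathrm{Vol}(M,\hat g_j)\to\infty$.

At $p\in F$, use $y=x/|x|^2$, where $x$ are normal coordinates of $h_N$, and put $\tilde h=|y|^4h_N$. At the infinity of $\R^4$, use $y=x$ and $\tilde h=\delta$. In both cases $\tilde h$ satisfies \eqref{end}, and the Lipschitz bound for $v$ gives
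\begin{equation}\label{lower}
w\ge-\log|y|-C.
\end{equation}
In particular the volume is infinite. By \eqref{schouten},
\begin{equation}\label{hess}
|\partial^2w|\le f+C|\partial w|^2\quad\text{for some }f\in L^2(dy).
\end{equation}

\emph{Step 1.} We claim that
\begin{equation}\label{morrey}
\sup_{s\le|y|/2}s^{-2}\int_{B(y,s)}|\partial w|^2\to0\quad\text{as }|y|\to\infty.
\end{equation}
Take $|y_n|\to\infty$ and $s_n\le|y_n|/2$, and apply Lemma \ref{reg} to $w(y_n+s_nz)$ minus its mean over $B_1$. The potentials tend to zero in $L^2_{\rm loc}$. If $s_n/|y_n|\to0$, the limit is the logarithm of a positive harmonic function on $\R^4$, so it is constant.

Otherwise we may instead rescale about the origin. The limit is then $\log(a+b|z|^{-2})$ on $\R^4\setminus\{0\}$, with $a,b\ge0$. Strong $H^1_{\rm loc}$ convergence allows us to pass to the limit in \eqref{schouten}. So $(a+b|z|^{-2})^{-1}$ has Hessian proportional to $\delta$, which forces $ab=0$.

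Let $\bar w(\rho)$ be the mean of $w$ on $\{\rho<|y|<2\rho\}$. By the preceding paragraph, the continuous function $\bar w(2\rho)-\bar w(\rho)$ can accumulate only at $0$ and $-2\log2$ as $\rho\to\infty$. So it converges to one of them, and \eqref{lower} excludes the second. Therefore $b=0$, and \eqref{morrey} follows.

\emph{Step 2.} We use the following fact: if a continuous function on an interval satisfies $I\le\eps+CI^2$ with $4C\eps<1$, and $I<1/(2C)$ at one point, then $I\le2\eps$ throughout.

Put $I(s)=\|\partial w\|_{L^4(B(y,s))}$ for $0<s\le|y|/2$. The Sobolev inequality on a ball, \eqref{hess} and \eqref{morrey} give $I\le o(1)+CI^2$ as $|y|\to\infty$, and $I(s)\to0$ as $s\to0$. Hence $\|\partial w\|_{L^4(\rho<|y|<2\rho)}\to0$ as $\rho\to\infty$.

Next, for $R\ge2R_0$, cutting off near the outer sphere and reflecting in the inner one gives
\begin{equation}\label{ann}
\|\phi\|_{L^4(R_0<|y|<R)}\le C\|\partial\phi\|_{L^2(R_0<|y|<R)}+C\|\phi\|_{L^4(R/2<|y|<R)}
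\end{equation}
with an absolute constant. Apply this to $\phi=\partial w$ with $R_0$ large. The same fact, now for $I(R)=\|\partial w\|_{L^4(R_0<|y|<R)}$, shows that $\partial w\in L^4$. Then $\partial^2w\in L^2$ by \eqref{hess}.
\end{proof}

\begin{lemma}\label{small}
Let $X$ be a Euclidean limit, with $g=e^{2w}\delta$. If $\|\Rm\|_{L^2(X)}$ is smaller than an absolute constant, then $F=\emptyset$ and
\[
\|\partial^2w\|_{L^2}+\|\partial w\|_{L^4}\le C\|\Rm\|_{L^2(X)}.
\]
In particular, $v$ is constant if $X$ is flat.
\end{lemma}

\begin{proof}
Let $R_*=\max_{p\in F}|p|$, or $R_*=0$ if $F$ is empty. For $R>R_*$ put $I(R)=\|\partial w\|_{L^4(|y|>R)}$. By Proposition \ref{ends}, this is finite and tends to zero at infinity. Let the outer radius tend to infinity in \eqref{ann} and use \eqref{schouten}. We get $I\le C\|\Rm\|_{L^2}+CI^2$, and hence $I\le C\|\Rm\|_{L^2}$ on $(R_*,\infty)$.

If $F\neq\emptyset$, then $R_*>0$, and Trudinger's inequality makes $e^{4w}$ integrable on $\{R_*<|y|<R_*+1\}$. This is impossible, because $e^w\ge|y-p|^{-1}$ for a point $p$ on the inner boundary. So $F=\emptyset$, and \eqref{schouten} gives the bound for $\partial^2w$.
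\end{proof}

\section{The trace on a blow-up limit}

\begin{proposition}\label{limit}
Let $(X,g)$ be a blow-up limit. Then $\kappa_{g,t}$ is integrable for large $t$, and
\[
\lim_{t\to\infty}\int_X\kappa_{g,t}\,dv_g=0.
\]
If $X$ is Euclidean and $\|\Rm\|_{L^2(X)}$ is smaller than an absolute constant, then for all $t>0$
\begin{equation}\label{dom}
\int_X|\kappa_{g,t}|\,dv_g\le C\int_X|\Rm|^2dv_g.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the outer part of an end.} The Poincar\'e inequality shows that the means of $w$ over overlapping balls or shells of comparable size differ by at most $C\|\partial w\|_{L^4}$, the norm being taken on their union. Let $\bar w(\rho)$ be as above. Then $\bar w(\rho)=o(\log\rho)$, so for large $t$ there is $\rho_t$ with $\rho_te^{\bar w(\rho_t)}=t$, and $\rho_t\to\infty$.

For $|y|\ge30\rho_t$, consider the equation
\begin{equation}\label{radius}
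\rho\,\exp\big(\text{mean of $w$ over }B(y,10\rho)\big)=t.
\end{equation}
The left side tends to $0$ with $\rho$. At $\rho=|y|/20$ it exceeds $t$, since the mean then differs from $\bar w(\rho_t)$ by $o(1)(1+\log(|y|/\rho_t))$. Choose a solution $\rho(y)\le|y|/20$.

Suppose $B(y,10\rho(y))$ meets $B(y',10\rho(y'))$, and put $L=|\log(\rho(y)/\rho(y'))|$. Comparing means along a chain of balls gives $L\le o(1)(1+L)$, so the two radii are within a factor $2$. Take a maximal disjoint family among the balls $B(y,\rho(y)/4)$. The corresponding balls $B(y,\rho(y))$ cover $\{|y|\ge30\rho_t\}$, and the balls $B(y,10\rho(y))$ have bounded overlap.

Dilate each of the latter to $B_{10}$. By \eqref{radius}, the metric $t^{-2}g$ becomes $\tilde h$ times $e^{2w'}$, where $w'$ is $w$ minus its mean. Lemma \ref{rough} applies, and the terms involving $\tilde h$ are $O(\rho(y)^4|y|^{-8})$. Summing,
\begin{equation}\label{outer}
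\int_{|y|\ge30\rho_t}|\kappa_{g,t}|\,dv_g\le C\int_{|y|\ge15\rho_t}\big(|\partial^2w|^2+|\partial w|^4+|y|^{-8}\big)dy\to0.
\end{equation}
In the situation of Lemma \ref{small}, equation \eqref{radius} has a solution for every $y\in\R^4$ and every $t>0$, and $\tilde h=\delta$. The same covering argument then gives \eqref{dom}.

\emph{Step 2: closing the ends.} On each end put $z=y/\rho_t$. Then $t^{-2}g=e^{2w_t}\tilde h_t$, where $w_t$ has mean zero on $\{1<|z|<2\}$. By \eqref{end}, $w_t\to0$ in $H^2$ and $\tilde h_t\to\delta$ in $C^2$ on compact subsets of $\{z\ne0\}$. Multiply $w_t$ and $\tilde h_t-\delta$ by a fixed cutoff equal to $1$ for $|z|\le40$ and to $0$ for $|z|\ge45$, keeping the same notation. Then identify opposite faces of the cube $[-50,50]^4$.

Doing this on every end produces a closed manifold $Y_t$. It consists of a fixed compact part of $X$, with the metric $t^{-2}g$, and one punctured torus $\Omega_t=\T\setminus\{|z|\le R_0/\rho_t\}$ for each end.

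By Lemma \ref{cross}, the densities $\kappa$ of $Y_t$ and of $(X,t^{-2}g)$ agree outside the regions $\{|z|\ge30\}$. By Lemma \ref{rough}, the integral of $|\kappa|$ over these regions of $Y_t$ tends to zero. With \eqref{trace} and \eqref{outer}, this gives
\begin{equation}\label{close}
\int_X\kappa_{g,t}\,dv_g=\Tr\Phi(\sqrt{\Delta_{Y_t}})+o(1).
\end{equation}

\emph{Step 3: a uniform Sobolev inequality.} Given $\eps>0$, we may fix $R_0$ so large that $\frac12\delta\le\tilde h_t\le2\delta$ and $\|\partial w_t\|_{L^4(\Omega_t)}\le\eps$ for large $t$. For a function $f$ on $Y_t$, put $\phi=e^{w_t}f$ on $\Omega_t$. On $\Omega_t$, the norms $\|f\|_{L^4}$ and $\|df\|_{L^2}$ in the metric of $Y_t$ are comparable to the Euclidean norms $\|\phi\|_{L^4}$ and $\|d\phi-\phi\,dw_t\|_{L^2}$. Reflection in the small sphere gives
\[
\|\phi\|_{L^4(\Omega_t)}\le C\|d\phi\|_{L^2(\Omega_t)}+C\|\phi\|_{L^1(1<|z|<2)},
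\]
with $C$ independent of the size of the hole. The last norm is at most $C\|f\|_{L^2(Y_t)}\|e^{-w_t}\|_{L^2(1<|z|<2)}$, and the final factor is bounded by Trudinger's inequality. For small $\eps$ we can absorb $\|\phi\,dw_t\|_{L^2}\le\eps\|\phi\|_{L^4}$.

On the fixed compact connected domain $D$ obtained from $X$ by deleting the sets $\{|y|>2R_0\}$, we have
\[
\|f\|_{L^4(D)}\le C\|df\|_{L^2(D)}+C\|f\|_{L^4(D\cap\{|y|>R_0\})},
\]
and this inequality is unchanged by scaling the metric. Altogether,
\begin{equation}\label{sob}
\|f\|_{L^4(Y_t)}\le C\big(\|df\|_{L^2(Y_t)}+\|f\|_{L^2(Y_t)}\big)
\end{equation}
uniformly in $t$.

For $s\le1$, the mean of $w_t$ on $\{s<|z|<2s\}$ is at most $\frac14\log(1/s)+C$ if $\eps$ is small. By Trudinger's inequality this shell has volume at most $Cs^3$. So $Y_t$ has bounded volume, and the complement of the regions $\{|z|\ge s\}$ has volume at most $Cs^3+o(1)$. The heat kernel bound implied by \eqref{sob} now gives
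\begin{equation}\label{weyl}
1+\lambda_k(Y_t)\ge ck^{1/2}.
\end{equation}

\emph{Step 4: convergence of the eigenvalues.} Let $Y$ be the disjoint union of the flat tori, one for each end. We claim that $\lambda_k(Y_t)\to\lambda_k(Y)$ for every $k$.

Smooth functions vanishing near the punctures are dense in $H^1(Y)$, and $e^{w_t}\to1$ in every $L^p$, $p<\infty$, away from the punctures. So the min-max principle gives $\limsup\lambda_k(Y_t)\le\lambda_k(Y)$.

Conversely, take orthonormal eigenfunctions $f_0,\dots,f_k$ of $Y_t$. By \eqref{sob}, the functions $\phi_i=e^{w_t}f_i$ are bounded in $L^4(\Omega_t)$ and in $H^1(\Omega_t)$. Along a subsequence they converge weakly in $H^1$ and strongly in $L^3$ away from the punctures, to elements of $H^1(Y)$. By \eqref{sob} and the volume estimate, no $L^2$ mass is lost near the punctures or in $D$. So the limits are orthonormal. Since $\phi_i\,dw_t\to0$ in $L^2$ away from the punctures, the energy of any linear combination is lower semicontinuous. Hence $\lambda_k(Y)\le\liminf\lambda_k(Y_t)$.

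By \eqref{weyl} and dominated convergence, $\Tr\Phi(\sqrt{\Delta_{Y_t}})\to\Tr\Phi(\sqrt{\Delta_Y})$. The limit is zero, because $\kappa$ vanishes on $\T$. Now use \eqref{close}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
We are in the case $r_j\to0$, and we must prove alternative (2). Put $E=a_2(g_*)/16\pi^2$, so that $\int q(\Rm_j)\,dv_{\hat g_j}=E$ for all $j$. By \eqref{trace}, the hypothesis on the eigenvalues, and \eqref{exp} for $g_*$, every fixed $t>0$ satisfies
\begin{equation}\label{key}
\int_M\kappa_{\hat g_j,t}\,dv_{\hat g_j}=\Tr\Phi(tr_j\sqrt{\Delta_{g_j}})=\Tr\Phi(tr_j\sqrt{\Delta_{g_*}})+o(1)\to E.
\end{equation}

\emph{Step 1: extraction of the limits.} Say that two sequences of points diverge if their $\hat g_j$-distance tends to infinity. We may assume that $\max v_j$ converges. If the limit is positive, let $x_j^1$ be a maximum point. It gives a global limit. Since $M\setminus F$ is connected, $v_j\to0$ along any sequence diverging from $x_j^1$.

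Now choose further sequences $x_j^\alpha$ successively. At each stage, consider all limits of $|\Rm_j|(y_j)$ along subsequences, where $y_j$ diverges from the sequences already chosen. Stop if their supremum is zero. Otherwise take a sequence that realizes at least half of it. By Lemma \ref{bdd} the curvature is uniformly Lipschitz and bounded in $L^2$, so these suprema tend to zero.

A diagonal subsequence gives at most countably many limits $(X_\alpha,g_\alpha)$, of which at most one is global, with $\sum_\alpha\int_{X_\alpha}|\Rm|^2<\infty$. All but finitely many of them satisfy \eqref{dom}. So for large $t$ the series $\sum_\alpha\int|\kappa_{g_\alpha,t}|$ converges. By Proposition \ref{limit} and dominated convergence,
\begin{equation}\label{sum}
\lim_{t\to\infty}\sum_\alpha\int_{X_\alpha}\kappa_{g_\alpha,t}\,dv_{g_\alpha}=0.
\end{equation}

Any sequence diverging from all the $x_j^\alpha$ gives a flat Euclidean limit. By Lemma \ref{small}, this limit is $(\R^4,\delta)$. Consequently, given $t\ge1$ and $\tau>0$, the following holds for all sufficiently large $n$ and $R$, and then for all large $j$. At each point $x$ of
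\[
U_j=M\setminus\bigcup_{\alpha\le n}B(x_j^\alpha,R)
\]
the injectivity radius exceeds $30t$, and $|\nabla^p\Rm_j|\le\tau$ on $B(x,30t)$ for $p\le2$.

\emph{Step 2: the remaining region.} Let $\nu_j$ be the spectral measure of $\Rm_j$ for the operator $\nabla^*\nabla$ on algebraic curvature tensors, with the inner product defined by $q$. It has mass $E$, and all its moments are bounded by Lemma \ref{bdd}. So we may assume that $\nu_j$ converges, together with its moments, to a measure $\nu$ of mass $E$ on $[0,\infty)$. For $A_j=(1+t^2\nabla^*\nabla)^{-1}\Rm_j$ we have
\[
\int q(A_j)=\int\frac{d\nu_j(\lambda)}{(1+t^2\lambda)^2}\le E,\qquad
t^2\int|\nabla A_j|^2\le C\int\frac{t^2\lambda\,d\nu_j(\lambda)}{(1+t^2\lambda)^2}.
\]

Fix $\eta>0$ and a large $t$, and let $\tau$ be small. Cover $U_j$ by balls $B(y_i,t)$ with $y_i\in U_j$, such that the balls $B(y_i,t/2)$ are disjoint. The overlap of the balls $B(y_i,11t)$ is bounded by an absolute constant.

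Apply Lemma \ref{fine} to $t^{-2}\hat g_j$ at each $y_i$, and let $m_i$ be the number $m$ in that lemma. We have $m_i\le C(t)\tau$, and Lemma \ref{bdd} gives $\sum_im_i^2\le C(t)\|\Rm_j\|_{H^5}^2\le C(t)$. Summing over $i$ and using $q\ge0$,
\[
\int_{U_j}\kappa_{\hat g_j,t}\le\int_Mq(A_j)+C\eta E+C_\eta t^2\int_M|\nabla A_j|^2+C(t,\eta)\tau .
\]
Here $C$ and $C_\eta$ do not depend on $t$.

The integral of $\kappa_{\hat g_j,t}$ over $B(x_j^\alpha,R)$ converges to the corresponding integral in $X_\alpha$. Let $j\to\infty$ and use \eqref{key}. Then let $R,n\to\infty$, and then $\tau\to0$. We obtain
\[
E\le\sum_\alpha\int_{X_\alpha}\kappa_{g_\alpha,t}+\int\frac{d\nu}{(1+t^2\lambda)^2}+C\eta E+C_\eta\int\frac{t^2\lambda\,d\nu}{(1+t^2\lambda)^2}.
\]
Now let $t\to\infty$, using \eqref{sum} and dominated convergence, and finally let $\eta\to0$. The result is
\[
E\le\nu(\{0\}).
\]
So $\nu$ is concentrated at $0$, and its first moment vanishes. This means that $\|\nabla\Rm_j\|_{L^2}\to0$. Every blow-up limit therefore has parallel curvature. Since it has infinite volume and square integrable curvature, it is flat.

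\emph{Step 3: conclusion.} Let $x_j$ be a point where the maximum in \eqref{norm} is attained, and let $X$ be the corresponding flat limit. If $X$ were Euclidean, \eqref{norm} would give $|dv|(0)=1$, whereas $v$ is constant by Lemma \ref{small}. So $X=M\setminus F$ is global, and its universal cover is $\R^4$.

The ends of $X$ are simply connected, so they lift to $|F|\cdot|\pi_1(X)|$ distinct ends of $\R^4$. Hence $F$ is a single point $p$, and $M$ is simply connected. The Weyl tensor of $h$ vanishes off $p$, and so everywhere. By Kuiper's theorem \cite{Kui}, a closed simply connected locally conformally flat manifold is conformal to the round sphere.

Finally, $dv_{g_j}=r_j^4v_j^{-4}dv_{h_j}$ has constant total mass and tends to zero on compact subsets of $M\setminus\{p\}$. This is alternative (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g_j\in[g_0]$ be isospectral to $g_1$, and apply Theorem \ref{main2} with $h_j=g_0$. If $(M,g_0)$ is not conformal to the round sphere, alternative (1) holds. Otherwise identify $M$ conformally with $S^4\subset\R^5$. By Hersch's lemma \cite{Her}, after pulling back each $g_j$ by a M\"obius transformation we may assume $\int_{S^4}x\,dv_{g_j}=0$. This excludes alternative (2). In both cases a subsequence converges smoothly to a metric in $[g_0]$. The limit is isospectral to $g_1$ because eigenvalues depend continuously on the metric.
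\end{proof}

\section*{Appendix: The proof of Lemma \ref{torus}}

\emph{Step 1: smooth dependence on the metric.} Put $h=\delta+\gamma$, $u=e^w$ and $\mu=\sqrt{\det h}$. The map $Uf=\mu^{1/2}u^2f$ is unitary from $L^2(dv_g)$ to $L^2=L^2(\T,dx)$. Define $L:H^1\to H^{-1}$ and $J:H^1\to L^2$ by
\[
\langle L\phi,\phi\rangle=\int\big(|d\phi-\phi\,dw|_h^2+u^2\phi^2\big)\mu\,dx,\qquad J\phi=\mu^{1/2}u\phi.
\]
For $\phi=uf$, the first expression is $\int(|df|_g^2+f^2)dv_g$, and $J\phi=Uf$. Hence
\[
R:=U(1+\Delta_g)^{-1}U^{-1}=JG,\qquad G:=L^{-1}J^*:L^2\to H^1.
\]
These formulas make sense for $(w,\gamma)$ near $0$ in $H^2\times C^2$, and ``smooth'' below refers to this parameter.

By Trudinger's inequality, $w\mapsto e^w$ is smooth from $H^2$ to each $L^p$ with $p<\infty$. Since $H^1\subset L^4$, the operator $L$ is smooth. It is invertible near $L_0=1+\Delta_\delta$. The Kato--Seiler--Simon inequality \cite[Chapter 4]{Sim}, whose proof applies equally on $\T$, gives $\|aL_0^{-1/2}\|_{\mathfrak S_8}\le C\|a\|_{L^8}$ in the Schatten class $\mathfrak S_8$. So $J$ and $R$ are smooth with values in $\mathfrak S_8$.

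If $f$ is an even Schwartz function, then $Uf(\sqrt{\Delta_g})U^{-1}=R^{10}\tilde f(R)$ for some $\tilde f\in C_c^\infty(\R)$. Fourier inversion and Duhamel's formula show that $\tilde f(R)$ is a smooth function of the bounded self-adjoint operator $R$, in the operator norm. In particular,
\[
U\Phi(\sqrt{\Delta_g})U^{-1}=JTJ^*,\qquad T=GR^8\tilde\Phi(R)G^*,
\]
where $T$ is smooth with values in the trace class operators $H^{-1}\to H^1$. Since $H^1\subset L^4$, restriction of the kernel to the diagonal maps this class boundedly to $L^2$. Comparing kernels gives $Uk_g=\mu^{1/2}\operatorname{diag}T$, which is therefore smooth with values in $L^2$. The same is true of
\[
US_g=\mu^{1/2}\big(S_h+6\Delta_hw-6|dw|_h^2\big).
\]
Thus $U\kappa_g$ is smooth with values in $L^2$, for any $\Psi$ of type 2.

\emph{Step 2: the choice of $\Psi$, and proofs of (a) and (b).} The derivative $\dot k$ of $k_{\delta+\gamma}$ at $\gamma=0$ commutes with translations. By locality it is convolution with an $O(4)$-equivariant distribution supported in $\overline{B_1}$. The Fourier transform of this distribution is a symmetric matrix $\mathcal M(\xi)$.

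Since $k$ vanishes on pullbacks of $\delta$, we have $\mathcal M(\xi)\xi=0$. Equivariance then gives $\mathcal M(\xi)=b(|\xi|)(|\xi|^2I-\xi\otimes\xi)$, and $\mathcal M(0)=0$. The function $b(s)=\operatorname{tr}\mathcal M(se_1)/3s^2$ is even, entire of exponential type at most $1$, and polynomially bounded on $\R$. The matrix $|\xi|^2I-\xi\otimes\xi$ is the symbol of the linearized scalar curvature $\dot S$. So $\dot k=b(\sqrt{\Delta_\delta})\dot S$.

Take $\Psi=b\Theta$, which is of type 2. Then $U\kappa_g$ and its first derivative vanish at the flat metric. This includes the $w$ direction, since a smooth variation $w$ is the same as $\gamma=2w\delta$, and smooth $w$ are dense in $H^2$. Taylor's theorem and the bound $\int|\kappa_g|dv_g\le C\|U\kappa_g\|_{L^2}$ give (a). It also gives (b), with $Q(\gamma)$ the coefficient of $s^2$ in $U\kappa_{\delta+s\gamma}$.

\emph{Step 3: proof of (c).} Let a subscript $i$ denote the coefficient of $s^i$ along $\delta+s\gamma$. For $i=1,2$, the operators $J_i$ and $L_i$ have coefficients that are polynomials of degree $i$ in $\gamma$, with no derivatives of $\gamma$. For $\gamma\in L^{24}$ we therefore have the following mapping properties.
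\begin{itemize}
\item $J_i\in\mathfrak S_8$, and $J_i^*$ maps $L^2$ into $L^{12/7}\subset W^{-1,3}$. These also hold for $i=0$.
\item $L_i$ maps $W^{1,p}$ to $W^{-1,p'}$, where $1/p'=1/p+i/24$.
\item $L_0^{-1}$ maps $W^{-1,p}$ to $W^{1,p}$ for $1<p<\infty$.
\end{itemize}
Since $\frac13+\frac2{24}<\frac12$, the operators $G_i:L^2\to H^1$ with $i\le2$ depend continuously on $\gamma\in L^{24}$. By Step 1, so do $R_i\in\mathfrak S_8$, $k_i\in L^2$, and the coefficients $\Theta_i,\Psi_i$ of $U\Theta(\sqrt\Delta)U^{-1}$ and $U\Psi(\sqrt\Delta)U^{-1}$ in the operator norm. The operators $\Theta_i,\Psi_i$ are compact, and
\[
Q(\gamma)=\Theta_0(\mu^{1/2}k)_2+\Theta_1k_1-\Psi_0(\mu^{1/2}S)_2-\Psi_1S_1.
\]

Let $\gamma_n\rightharpoonup\gamma$ in $H^2$. Then $\gamma_n\to\gamma$ in $L^{24}$ and in $W^{1,3}$. So $S_1$ converges weakly in $L^2$, and $(\mu^{1/2}k)_2$ converges in $L^{3/2}$. The term $(\mu^{1/2}S)_2$ is a sum of products $\gamma\,\partial^2\gamma$ and $\partial\gamma\,\partial\gamma$, so it converges weakly in $L^{3/2}$. As $\Theta_0$ and $\Psi_0$ have smooth kernels, all four terms of $Q$ converge in $L^2$. The bound in (c) follows from continuity at $0$ and homogeneity.

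\emph{Step 4: proofs of (d) and of $\Psi(0)=0$.} Locality of $Q$ is inherited from $\kappa$. If $\psi_s$ is the flow of $Z$, then $\psi_s^*(\delta+s\gamma)=\delta+s(\gamma+\mathcal L_Z\delta)+O(s^2)$. Comparing the coefficients of $s^2$ in $\kappa_{\psi_s^*(\delta+s\gamma)}=\psi_s^*\kappa_{\delta+s\gamma}$ gives $Q(\gamma+\mathcal L_Z\delta)=Q(\gamma)$.

For any fixed metric on a closed manifold, \eqref{exp} and \eqref{Phi} give
\[
\kappa_{g,t}=-t^{-2}\Psi(0)S+q(\Rm)+c'\Delta S+O(t^2)
\]
with a universal constant $c'$. On the other hand, apply (a) and locality to $t^{-2}g$ in normal coordinates at $x$. This shows that the mean of $|\kappa_{g,t}|$ over $B(x,t)$ is $O((|\Rm(x)|+t)^2)$. A point with $S\ne0$ then gives $\Psi(0)=0$. The origin of $e^{2|x|^4}\delta$, where $\Rm=0$ and $\Delta S\ne0$, gives $c'=0$. Thus $\kappa_{g,t}\to q(\Rm)$ uniformly.

Finally, let $g=\delta+\gamma_A$ near the origin. In dilated coordinates $t^{-2}g=\delta+t^2\gamma_A$, so the density $\kappa$ of this metric equals $t^4(q(A)+o(1))$ on $B_2$. By (b), $Q(\gamma_A)=q(A)$ on $B_2$. \qed

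\end{document}
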